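\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\smax}{\sigma_{\max}}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}

\title[Eigenfunction Bounds for Harmonic Oscillators]{Sharp Eigenfunction Bounds for Harmonic Oscillators with Arbitrary Frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Harmonic oscillator, resonance, spectral projection}

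\begin{document}

\begin{abstract}
We determine the sharp order of the $L^2\to L^q$ norms of the eigenspace projections of $-\Delta+\sum_j\omega_j^2x_j^2$ on $\R^d$, for every dimension, every frequency vector $\omega$, and every $2\le q\le\infty$. For equal frequencies the answer is known from the work of Thangavelu, Karadzhov, Koch--Tataru, and Jeong--Lee--Ryu. In general the exponent is given by an explicit formula in the ranks over $\Q$ of the subfamilies of frequencies. Logarithmic factors occur only for $q=4$ and $q=\infty$, and we find their exact powers. The proof combines a factorization along extremal subfamilies with an estimate for an oscillatory integral in several time variables, obtained by decomposing relative to its degeneracy set.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega\in(0,\infty)^d$ and $H_\omega=-\Delta+\sum_{j=1}^d\omega_j^2x_j^2$. Up to a rotation, every Schr\"odinger operator on $\R^d$ with a positive definite quadratic potential has this form. After dilating the coordinates, we may and do write
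\[
H_\omega=2\sum_{j=1}^d\omega_jH_j,\qquad H_j=\tfrac12(-\partial_{x_j}^2+x_j^2).
\]
The products $h_k(x)=\prod_jh_{k_j}(x_j)$, $k\in\N_0^d$, of normalized Hermite functions form an eigenbasis, with eigenvalues $\sum_j\omega_j(2k_j+1)$. We write $\Pi_\lambda$ for the projection onto the eigenspace with eigenvalue $\lambda$.

\subsection{Background and the main result}
We study $\|\Pi_\lambda\|_{2\to q}$, which is the largest $L^q$ norm of an $L^2$-normalized eigenfunction. Put
\[
\delta=\delta_q=\frac12-\frac1q,\qquad 2\le q\le\infty .
\]
When all frequencies are equal and $d\ge2$,
\begin{equation}\label{iso}
\|\Pi_\lambda\|_{2\to q}\sim\lambda^{\max\{-\frac\delta2,\ \frac{d\delta-1}6,\ \frac{d\delta-1}2\}} .
\end{equation}
For $q\ne2(d+3)/(d+1)$ this is due to Thangavelu \cite{Th}, Karadzhov \cite{Ka}, and Koch--Tataru \cite{KT}. The remaining exponent was settled by Jeong--Lee--Ryu, in \cite{JLR1} for $d\ge3$ and in \cite{JLR2} for $d=2$. Xie--Zhang \cite{XZ} gave another proof for $d=2$. When $d=1$, an extra factor $(\log\lambda)^{1/4}$ is present at $q=4$ \cite{Mk}.

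Koch and Tataru also treated general potentials of quadratic growth \cite[Section~4]{KT}. Their result gives the upper bound in \eqref{iso} for every $\omega$, with a logarithmic loss at $q=2(d+3)/(d+1)$. It does not take the arithmetic of $\omega$ into account. However, the eigenspaces depend on all the rational relations among the frequencies. If there are none, the spectrum is simple and the problem is one-dimensional. Arnaiz and Maci\`a \cite{AM} described the semiclassical measures for an arbitrary set of relations. As far as we know, the sharp $L^q$ bounds have not been determined, apart from the cases that reduce to products of isotropic oscillators.

An eigenfunction of $H_\omega$ is a joint eigenfunction of as many commuting operators as there are rationally independent frequencies. Improved bounds for joint eigenfunctions have been obtained by Marshall \cite{Ma}, Tacy \cite{Ta}, and Harris--Hou--Huang \cite{HHH}. They require nondegeneracy conditions which fail here, both at the turning points and when some of the modes carry little energy. Both phenomena affect the answer.

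Let $E=\{1,\dots,d\}$. For $S\subset E$, let $r(S)$ be the dimension of the $\Q$-linear span of $\{\omega_j:j\in S\}$, and set
\[
F_q(S)=\delta|S|-r(S),\qquad F_q^*=\max_{S\ne\emptyset}F_q(S),\qquad
\beta(q)=\max\Big\{-\frac\delta2,\ \frac{F_q^*}6,\ \frac{F_q^*}2\Big\}.
\]
We call an inclusion $S\subsetneq S'$ \emph{cyclic} if there are positive integers $c_j$ such that $\sum_{j\in S'\setminus S}c_j\omega_j$ lies in the $\Q$-span of $\{\omega_j:j\in S\}$. Let $\mathfrak k$ be the largest number of cyclic steps in a chain $S_0\subsetneq\dots\subsetneq S_J$ of nonempty sets with $F_\infty(S_i)=F^*_\infty$ for all $i$. Finally, define
\[
\kappa(q)=\begin{cases}
1/4,& q=4\ \text{ and }\ F_4^*=-3/4,\\
\mathfrak k/2,& q=\infty,\\
0,&\text{otherwise.}
\end{cases}
\]

\begin{thm}\label{thm:main}
Let $d\ge1$, $\omega\in(0,\infty)^d$, and $2\le q\le\infty$. For all sufficiently large $\Lambda$,
\[
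\max_{\Lambda\le\lambda\le2\Lambda}\|\Pi_\lambda\|_{2\to q}\sim\Lambda^{\beta(q)}(\log\Lambda)^{\kappa(q)},
\]
where $\lambda$ runs over the eigenvalues of $H_\omega$ and the constants depend only on $\omega$ and $q$.
\end{thm}

The maximum is needed because neighboring eigenspaces can have very different dimensions. We record some special cases.
\begin{itemize}
\item If $d\ge2$ and $r(E)=1$, so that the classical flow is periodic, the order is that of \eqref{iso}, with no logarithm for any $q$. If $r(E)\ge2$, then $F_q^*\le(d-1)\delta-1$, and the Koch--Tataru bound improves by a power for every $q>2(d+3)/(d+1)$.
\item For $q<\infty$, the normalized eigenfunctions are bounded in $L^q$ if and only if $\delta|S|\le r(S)$ for all $S$.
\item If $\omega_j=1+j\sqrt2$ and $d\ge6$, then $r(S)=\min(|S|,2)$. There is no logarithm, and the critical exponents are $2(d+3)/(d-1)$ and $2d/(d-4)$.
\item Suppose the frequencies are $1,\alpha_1,1-\alpha_1,\dots,\alpha_n,1-\alpha_n$, where $\alpha_i\in(0,1)$ and $1,\alpha_1,\dots,\alpha_n$ are rationally independent. Then the sharp $L^\infty$ bound is $\lambda^{-1/12}(\log\lambda)^{n/2}$. Thus arbitrarily large powers of the logarithm occur.
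\end{itemize}

\subsection{Decay in the presence of turning points}
The difficult range is $F_q^*<0$, where the norms decay. There we single out one mode that carries a fixed proportion of the energy, and use the following estimate.

\begin{thm}\label{thm:decay}
Let $2<q<\infty$, $0<\nu\le\delta$, and $\nu<1/4$. Assume that $F_q(E)\le-3\nu$, and that for every nonempty $S\subsetneq E$,
\begin{equation}\label{hyp}
F_q(S)<-3\nu\quad\text{if }1\in S,\qquad F_q(S)<-\nu\quad\text{if }1\notin S.
\end{equation}
If $\lambda\ge1$ and $u$ is an eigenfunction of $H_\omega$ in the span of $\{h_k:k_1\ge\lambda\}$, then $\|u\|_q\lesssim\lambda^{-\nu/2}\|u\|_2$.
\end{thm}

The case $F_q(E)=-3\nu=-3\delta$ contains the endpoint theorems of \cite{JLR1,JLR2}. We do not use those theorems.

\subsection{Strategy of the proof}
The argument has three parts.

\medskip\noindent
\emph{Factorization.} The norm for a family of frequencies is at most the norm for a subfamily times the norm for the quotient family (Lemma~\ref{lem:factor}). Splitting along a set where $F_q$ is maximal reduces the problem to families with strict inequalities such as \eqref{hyp}. This step is modelled on the factorization of Brascamp--Lieb inequalities through critical subspaces \cite{BCCT}.

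\medskip\noindent
\emph{Decomposition relative to the degeneracy set.} We majorize the projection by an integral of Mehler kernels over $r(E)$ time variables. We then consider the second derivative $G$ of the phase, taken once along the Hamiltonian flow and once in the radial direction. Where $G$ has relative size $\ep$, the kernel estimate loses $\ep^{-1/2}$ and the $L^2$ estimate gains $\ep^{1/2}$. For the isotropic planar oscillator, a decomposition of this type, continued down to the cubic scale, was carried out in \cite{JLR2} in terms of a discriminant. It has its roots in the theory of fold singularities \cite{PS,GS}. The new point here is that, for any number of time variables, $G$ vanishes transversally along rays (Lemma~\ref{lem:ray}). Together with a coherent state expansion, this gives both estimates.

\medskip\noindent
\emph{Summation.} The dyadic bounds are summed using the greedy algorithm. At a critical exponent all time scales contribute equally, and we sum them by the method of Keel--Tao \cite{KeT}.

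\subsection*{Organization of the paper}
Section~\ref{sec:red} contains the reductions and the estimates that need no oscillation. The function $G$ is studied in Section~\ref{sec:geo}, and the oscillatory estimate is proved in Section~\ref{sec:loc}. Section~\ref{sec:sup} deals with $q=\infty$. In Section~\ref{sec:end} we prove the two theorems.

\subsection*{Notation}
Implicit constants may depend on the frequencies and the exponents, but not on $\lambda$, on the joint eigenvalue $m$, or on any dyadic parameter. We fix a nonnegative $\psi\in C_c^\infty((1/2,2))$ with $\sum_{\tau\in2^\Z}\psi(s/\tau)=1$ for $s>0$. We put $\psi_0(s)=1-\sum_{\tau\ge2}\psi(|s|/\tau)$, with $\tau$ dyadic.

\section{Reduction to a localized oscillatory integral}\label{sec:red}

\subsection{Systems of frequencies}
A \emph{system} is a finite family $\cV=(v_j)_{j\in E}$ in a vector space over $\Q$. The main example is $(\omega_j)$ in $\R$. For a general system we put $n=|E|$ and define $r(S)$ and $F_q(S)$ as before. The restriction $\cV|S$ is $(v_j)_{j\in S}$. The quotient $\cV/S$ consists of the classes of the $v_j$, $j\notin S$, modulo the span of $\cV|S$. Note that
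\begin{equation}\label{quot}
F_q^{\cV/S}(S')=F_q(S\cup S')-F_q(S).
\end{equation}

For $K\subset\N_0^E$, let $N(\cV;K)$ be the supremum of $\|u\|_q/\|u\|_2$ over finite linear combinations $u$ of functions $h_k$, $k\in K$, that have a common value of $\sum k_jv_j$. We write $N(\cV)$ if $K=\N_0^E$, and $N_\lambda(\cV)$ if $K=\{k:\max k_j\le\lambda\}$. For the empty system these numbers equal $1$.

\begin{lem}\label{lem:factor}
$N(\cV;K'\times K'')\le N(\cV|S;K')\,N(\cV/S;K'')$.
\end{lem}

\begin{proof}
Write $u(x',x'')=\sum_{k''}u_{k''}(x')h_{k''}(x'')$ with $x'\in\R^S$. The class of $\sum_{j\notin S}k_j''v_j$ in the quotient is the same for all terms. Hence
\[
\|u(x',\cdot)\|_q\le N(\cV/S;K'')\Big(\sum_{k''}|u_{k''}(x')|^2\Big)^{1/2}.
\]
Each $u_{k''}$ is a competitor for $N(\cV|S;K')$. Since $q\ge2$, Minkowski's inequality finishes the proof.
\end{proof}

\subsection{Decomposition in the time variables}
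Assume that no $v_j$ is zero. Identify the span of $\cV$ with $\Q^r\subset\R^r$, where $r=r(E)$, and put $\ell_j(t)=v_j\cdot t$. Choose a Euclidean norm on $\R^r$ with $\max_j|\ell_j(t)|\le|t|$. With $\mathbf H=\sum v_jH_j$ and $m\in\R^r$, define
\[
T_m[\chi]=\int\chi(t)e^{im\cdot t}e^{-it\cdot\mathbf H}\,dt=\widehat\chi(\mathbf H-m).
\]
Fix $\rho\in C_c^\infty(\{|t|<1/8\})$ with $\widehat\rho\ge0$ and $\widehat\rho(0)=1$. Let $M\ge0$ be a bounded function of the $H_j$ whose eigenvalue on $h_k$ is $\gtrsim1$ for $k\in K$. The projection onto a joint eigenspace, restricted to $k\in K$, is then dominated by a constant multiple of $MT_m[\rho]$ for some $m$. By duality,
\begin{equation}\label{major}
N(\cV;K)^2\lesssim\sup_m\|MT_m[\rho]\|_{q'\to q}.
\end{equation}

By Mehler's formula, when $0<|\ell_j|<\pi$ for all $j$, the kernel of $e^{-it\cdot\mathbf H}$ is $\prod_j(2\pi i\sin\ell_j)^{-1/2}e^{i\Phi}$, where
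\begin{equation}\label{phase}
\Phi(x,y,t)=\sum_j\phi_j(\ell_j(t)),\qquad \phi_j(s)=a_j^2\cot\frac s2-b_j^2\tan\frac s2,
\end{equation}
and $a=(x-y)/2$, $b=(x+y)/2$. Interpolation with unitarity gives
\begin{equation}\label{disp}
\|e^{-it\cdot\mathbf H}\|_{q'\to q}\lesssim\prod_j|\ell_j(t)|^{-\delta},\qquad|t|\le1 .
\end{equation}

A \emph{bump at scale} $\tau\le1/4$ is a function $\chi$ supported in $\{\tau/2\le|t|\le2\tau\}$ with $|\partial^\alpha\chi|\lesssim_\alpha\tau^{-|\alpha|}$. Thus $\rho$ is a sum of bumps, one for each dyadic $\tau\le1/8$. For a tuple $\sigma=(\sigma_j)_{j\in E}$ of dyadic numbers $\sigma_j\le1$, put
\[
\chi_\sigma(t)=\prod_j\psi\Big(\frac{|\ell_j(t)|}{\sigma_j}\Big),\qquad
\cR_\sigma=\{t:\sigma_j/2<|\ell_j(t)|<2\sigma_j\ \text{for all }j\}.
\]
If $\chi$ is a bump at scale $\tau$ and $\chi\chi_\sigma\neq0$, then $\smax\sim\tau$ and $\smax\le1/2$.

List the indices so that $\sigma_j$ is nondecreasing. Let $B$ be the set of those $j$ for which $v_j$ is not in the span of its predecessors. Then
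\begin{equation}\label{z}
z_j=\ell_j(t)/\sigma_j,\qquad j\in B,
\end{equation}
are linear coordinates on $\R^r$, and every $\ell_i/\sigma_i$ is a linear form in $z$ with bounded coefficients. The sets $S_u=\{j:\sigma_j<e^{-u}\}$ are initial segments of the list, so $|B\cap S_u|=r(S_u)$. Consequently
\begin{equation}\label{w}
w_q(\sigma):=\prod_{j\in B}\sigma_j\prod_{j\in E}\sigma_j^{-\delta}=\exp\int_0^\infty F_q(S_u)\,du .
\end{equation}
Since $|\cR_\sigma|\lesssim\prod_{j\in B}\sigma_j$, \eqref{disp} gives
\begin{equation}\label{trivial}
\|T_m[\chi\chi_\sigma]\|_{q'\to q}\lesssim w_q(\sigma).
\end{equation}
If $F_q(S)\le-\gamma<0$ for all nonempty $S\subsetneq E$, then \eqref{w} yields
\begin{equation}\label{strict}
w_q(\sigma)\le\smax^{-F_q(E)}(\smin/\smax)^\gamma .
\end{equation}
Also, as $\smin/\smax\le\prod_j(\sigma_j/\smax)^{1/n}$,
\begin{equation}\label{sum}
\sum_{\sigma:\,\smax\sim\tau}(\smin/\smax)^\gamma\lesssim1 .
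\end{equation}

The main analytic result improves \eqref{trivial} for a system of positive frequencies.

\begin{thm}\label{thm:core}
Let $\cV=(\omega_j)$, $\lambda\ge1$, and $\Psi=H_1(H_1+\lambda)^{-1}$. Let $2<q<\infty$, $0<\nu\le\delta$, and $\nu<1/4$. Then, for every bump $\chi$,
\[
\|\Psi\,T_m[\chi\chi_\sigma]\|_{q'\to q}\lesssim w_q(\sigma)\,(\lambda\sigma_1^2\smin)^{-\nu}.
\]
\end{thm}

It is proved in Sections~\ref{sec:geo} and \ref{sec:loc}.

\subsection{Summation at a critical exponent}
The next lemma adapts \cite[Section~5]{KeT}.

\begin{lem}\label{lem:KT}
Let $2<q<\infty$ and $L,c>0$, and let $M\ge0$ be a bounded function of the $H_j$. Suppose that
\[
\|MT_m[\chi]\|_{p'\to p}\lesssim L^{\delta_p}\tau^{c(\delta_q-\delta_p)}
\]
for all $p$ near $q$, all $m$, and all bumps $\chi$ at scale $\tau$. Then $\|MT_m[\rho]\|_{q'\to q}\lesssim L^{\delta_q}$, uniformly in $L$, $M$, and $m$.
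\end{lem}

\begin{proof}
Let $p<q$ be near $q$. Summing over the scales below $\tau$, we see that the positive operators $MT_m[\rho(\cdot/\tau)]$ satisfy the bound in the hypothesis. For a bump $\chi$ at scale $\tau$,
\[
|\widehat\chi(\zeta)|\lesssim\tau^r(1+\tau|\zeta|)^{-r-1}\lesssim\int(1+|\mu|)^{-r-1}\,\tau^r\widehat\rho(\tau\zeta-\mu)\,d\mu .
\]
Hence $A=MT_m[\chi]$ satisfies $\inp{|A|f}{f}\lesssim L^{\delta_p}\tau^{c(\delta_q-\delta_p)}\|f\|_{p'}^2$. Put $\mu_\tau=(L\tau^{-c})^{1/2}$. From $|\inp{Af}g|^2\le\inp{|A|f}f\inp{|A|g}g$ we get
\begin{equation}\label{off}
\|A\|_{p_1'\to p_2}\lesssim L^{\delta_q}\mu_\tau^{\delta_{p_1}+\delta_{p_2}-2\delta_q}
\end{equation}
for $p_1,p_2<q$ near $q$. By hypothesis, \eqref{off} also holds for $p_1=p_2>q$. The Riesz--Thorin theorem extends it to a full neighborhood of $(q,q)$.

By \cite[Lemma 5.1]{KeT} we can write $f=\sum_i\alpha_if_i$, where $|f_i|\lesssim2^{-i/q'}$, $f_i$ is supported in a set of measure $O(2^i)$, and $\|\alpha\|_{\ell^{q'}}\lesssim\|f\|_{q'}$. Write $g=\sum_l\alpha'_lg_l$ in the same way. Since $\|f_i\|_{p'}\lesssim2^{i(\delta_p-\delta_q)}$, a suitable choice of $p_1,p_2$ in \eqref{off} gives
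\[
|\inp{Af_i}{g_l}|\lesssim L^{\delta_q}\,2^{-\gamma|i+\log_2\mu_\tau|-\gamma|l+\log_2\mu_\tau|}
\]
for some $\gamma>0$. For dyadic $\tau$, the numbers $\log_2\mu_\tau$ form an arithmetic progression with step $c/2$. Summing over the bumps that make up $\rho$, we obtain
\[
|\inp{MT_m[\rho]f}g|\lesssim L^{\delta_q}\|\alpha\|_{\ell^2}\|\alpha'\|_{\ell^2}.
\]
This suffices because $q'\le2$.
\end{proof}

\subsection{Estimates without oscillation}
The next two propositions hold for arbitrary systems. This matters because positivity of the frequencies is lost in a quotient.

\begin{prop}\label{prop:bdd}
If $2<q<\infty$ and $F_q(S)\le0$ for all $S\subset E$, then $N(\cV)\lesssim1$.
\end{prop}

\begin{proof}
The hypothesis excludes zero vectors. We use induction on $n$. If $F_q(S)=0$ for some nonempty $S\subsetneq E$, then $\cV|S$ and $\cV/S$ satisfy the hypothesis by \eqref{quot}, and Lemma~\ref{lem:factor} applies.

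Otherwise, \eqref{trivial}--\eqref{sum} give $\|T_m[\chi]\|_{p'\to p}\lesssim\tau^{r-n\delta_p}$ for $p$ near $q$ and bumps at scale $\tau$. If $r>n\delta_q$, we sum in $\tau$. If $r=n\delta_q$, we use Lemma~\ref{lem:KT} with $L=1$ and $c=n$. In both cases \eqref{major} completes the proof.
\end{proof}

\begin{prop}\label{prop:grow}
Let $2<q\le\infty$, and suppose that no $v_j$ is zero. If $F_q(S)<F_q(E)$ for all $S\subsetneq E$, including $S=\emptyset$, then $N_\lambda(\cV)\lesssim\lambda^{F_q(E)/2}$ for $\lambda\ge2$.
\end{prop}

\begin{proof}
We may take $\lambda$ dyadic. Use \eqref{major} with $M=\exp(-\sum H_j/\lambda)$. Mehler's formula at complex time shows that $\|Me^{-it\cdot\mathbf H}\|_{q'\to q}\lesssim\prod_j(|\ell_j|+\lambda^{-1})^{-\delta}$. Hence $N_\lambda(\cV)^2\lesssim\sum w_q(\sigma)$, where the sum is over $\lambda^{-1}\le\sigma_j\le1$. For such $\sigma$, the set $S_u$ is empty for $u\ge\log\lambda$ and differs from $E$ for $u\ge\log(1/\smax)$. So \eqref{w} gives $w_q(\sigma)\le\lambda^{F_q(E)}(\lambda\smax)^{-\gamma}$ for some $\gamma>0$, and this is summable.
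\end{proof}

\section{Geometry of the degeneracy set}\label{sec:geo}

In this section and the next, $\cV=(\omega_j)$. The identification of its span with $\Q^r$ is given by a basis consisting of $r$ real numbers. If $t_*\in\R^r$ is the vector of these numbers, then
\[
\ell_j(t_*)=\omega_j>0\qquad\text{for all }j .
\]
We fix $\sigma$ with $\smax\le1/2$, and write $\theta=\smin$ and $\cR=\cR_\sigma$. We use the coordinates \eqref{z} on $\cR$ and measure its subsets by $dz$. Note that $|z|\sim1$ on $\cR$.

\subsection{The function $G$}
The final and initial momenta associated with \eqref{phase} are
\[
\xi_j=\partial_{x_j}\Phi=a_j\cot\frac{\ell_j}2-b_j\tan\frac{\ell_j}2,\qquad
\eta_j=-\partial_{y_j}\Phi=a_j\cot\frac{\ell_j}2+b_j\tan\frac{\ell_j}2 .
\]
Direct computation gives
\begin{equation}\label{ids}
\xi_j=\eta_j\cos\ell_j-y_j\sin\ell_j,\qquad \phi_j''(\ell_j)=\frac{\xi_j\eta_j}{\sin\ell_j}.
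\end{equation}
For $t\in\cR$,
\[
|\xi|^2+|\eta|^2\sim V(x,y)^2:=\sum_j\big(a_j^2\sigma_j^{-2}+b_j^2\sigma_j^2\big).
\]
We define
\begin{equation}\label{G}
G=\partial_t^2\Phi\,[\theta t_*,t]=\theta\sum_j\omega_j\ell_j\phi_j''(\ell_j)
=\theta\sum_j\omega_j\frac{\ell_j}{\sin\ell_j}\,\xi_j\eta_j .
\end{equation}
Thus $|G|\lesssim\theta V^2$. The vectors $\theta t_*$ and $t$ have bounded $z$-coordinates, so
\begin{equation}\label{hess}
\|\partial_z^2\Phi\|\gtrsim|G|\qquad\text{on }\cR .
\end{equation}
Interchanging $x$ and $y$ preserves $\Phi$, $V$, and $G$, and replaces $(\xi,\eta)$ by $(-\eta,-\xi)$.

\subsection{Transversality along rays}
By \eqref{ids}, we can regard $G$ either as a function of $(x,y,t)$ or as a function of $(y,\eta,t)$.

\begin{lem}\label{lem:ray}
Let $D>0$.
\begin{itemize}
\item[(i)] For fixed $(x,y)$, $\ |\{z\in\cR:|G|\le D\}|\lesssim D/(\theta V^2)$.
\item[(ii)] For fixed $(y,\eta)$, $\ |\{z\in\cR:|G|\le D\}|\lesssim D/(\theta|\eta|^2)$.
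\end{itemize}
\end{lem}

\begin{proof}
Let $t\in\cR$ and $\ell_j=\ell_j(t)$. The set $\{s>0:st\in\cR\}$ is an interval contained in $(1/4,4)$. By polar coordinates in $z$, it suffices to show that on this interval the derivative of $g(s)=s^{-1}G(st)$ is at most $-c\theta V^2$ in case (i), and at most $-c\theta|\eta|^2$ in case (ii).

In case (i), $g'(s)=\theta\sum_j\omega_j\ell_j^2\phi_j'''(s\ell_j)$. We have
\[
\phi_j'(v)=-\tfrac12\big(a_j^2\csc^2(v/2)+b_j^2\sec^2(v/2)\big),
\]
together with $(\csc^2)''\ge2\csc^4$ and $(\sec^2)''\ge2$. Hence $-\phi_j'''(v)\gtrsim a_j^2v^{-4}+b_j^2$, and $-g'\gtrsim\theta V^2$.

In case (ii), \eqref{ids} and \eqref{G} give
\[
g(s)=\theta\sum_j\omega_j\ell_j\big(\eta_j^2\cot(s\ell_j)-y_j\eta_j\big).
\]
Therefore $-g'(s)=\theta\sum_j\omega_j\ell_j^2\eta_j^2\csc^2(s\ell_j)\gtrsim\theta|\eta|^2$.
\end{proof}

\subsection{Rescaled variables}
Put $X_j=\sigma_j^{-1/2}x_j$ and $Y_j=\sigma_j^{-1/2}y_j$. Then
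\begin{equation}\label{resc}
\Phi=\sum_j\frac{\sigma_j}{2\sin\ell_j}\big((X_j^2+Y_j^2)\cos\ell_j-2X_jY_j\big).
\end{equation}
For $z\in\cR$, the Hessian of $\Phi$ in $(X,Y)$ and the inverse of $\partial_X\partial_Y\Phi$ are uniformly bounded. Since $\theta\le\sigma_j$, the quantities
\begin{equation}\label{forms}
\theta^{1/2}\xi_j,\qquad\theta^{1/2}\eta_j,\qquad\theta^{1/2}a_j\sigma_j^{-1},\qquad\theta^{1/2}b_j\sigma_j
\end{equation}
are linear forms in $(X,Y)$ with bounded coefficients. They are also linear forms with bounded coefficients in $(Y,\Xi)$, where $\Xi_j=-\partial_{Y_j}\Phi=\sigma_j^{1/2}\eta_j$. In particular, in either set of variables, $G$ is a quadratic form with bounded coefficients, and its gradient is $O(\theta^{1/2}V)$.

\section{Estimates for the localized pieces}\label{sec:loc}

We call $A(X,Y,z)$ \emph{admissible} if it vanishes for $z$ outside $\cR$ and $|\partial_{X,Y}^\alpha\partial_z^{\alpha'}A|\lesssim_\alpha1$ for all $\alpha$ and $|\alpha'|\le1$. Let $\cO[A]$ be the operator in the rescaled variables with kernel
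\[
\cO[A](X,Y)=\int A(X,Y,z)\,e^{i(\Phi+m\cdot t)}\,dz .
\]

\begin{prop}\label{prop:R}
Let $R\ge1$, and let $A$ be admissible and supported in $\{\theta V^2\le2R\}$. If $R>1$, assume also that $\theta V^2\ge R/2$ on its support. Then, for $q$ and $\nu$ as in Theorem~\ref{thm:core},
\[
\|\cO[A]\|_{q'\to q}\lesssim R^{-\nu}.
\]
\end{prop}

\subsection{Decomposition relative to $\{G=0\}$}
Let $R>1$, and let $\ep_*$ be the dyadic number in $[R^{-1/3},2R^{-1/3})$. We write $A=\sum_{\ep\ge\ep_*}A_\ep$, where $\ep$ is dyadic and
\[
A_{\ep_*}=A\,\psi_0\Big(\frac{G}{\ep_*R}\Big),\qquad A_\ep=A\,\psi\Big(\frac{|G|}{\ep R}\Big)\quad(\ep>\ep_*).
\]
Only $\ep\lesssim1$ occurs. On the support of $A$, the gradient of $G/(\ep R)$ in $(X,Y)$ is $O(\ep^{-1}R^{-1/2})=O(1)$, and its Hessian is bounded. Thus all $(X,Y)$-derivatives of $A_\ep$ are uniformly bounded. We shall prove
\begin{align}
\|\cO[A_\ep]\|_{1\to\infty}&\lesssim(\ep R)^{-1/2},\label{e:1inf}\\
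\|\cO[A_\ep]\|_{2\to2}&\lesssim\ep^{1/2}.\label{e:22}
\end{align}

These bounds imply the proposition for $R>1$. Indeed, since $\ep^2R\ge1$ and $\nu\le\delta$, interpolation gives
\[
\|\cO[A_\ep]\|_{q'\to q}\lesssim\ep^{1/2}(\ep^2R)^{-\delta}\le R^{-\nu}\ep^{1/2-2\nu},
\]
which is summable because $\nu<1/4$. For $R=1$ the kernel is bounded, and $L^2$ boundedness follows from Lemma~\ref{lem:packet} below.

\subsection{The kernel estimate}
For $\ep=\ep_*$, Lemma~\ref{lem:ray}(i) bounds the kernel by $C\ep_*\sim(\ep_*R)^{-1/2}$.

Now let $\ep>\ep_*$ and fix $(x,y)$. Consider the finitely many directions $\mathbf v$ in $z$-space that are either coordinate vectors or sums of two coordinate vectors. Partition $\cR$ into sets $Z_{\mathbf v}$, according to the first $\mathbf v$ in a fixed order that maximizes $|\partial_{\mathbf v}^2\Phi|$. By \eqref{hess} and polarization, $|\partial_{\mathbf v}^2\Phi|\gtrsim\ep R$ on
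\[
Z'_{\mathbf v}=Z_{\mathbf v}\cap\{\ep R/2<|G|<2\ep R\}.
\]

We use the following case of Khovanskii's theorem \cite{Kh}. Consider a polynomial of degree at most $J$ in $s,\tan(c_1s+c_1'),\dots,\tan(c_ds+c_d')$, on an interval where these functions are finite. Then it either vanishes identically or has at most $C(J,d)$ zeros, whatever the coefficients are.

A line parallel to $\mathbf v$ meets $\cR$ in at most $2^d$ intervals. On these, $G$, $\partial_{\mathbf v}G$, and the second derivatives of $\Phi$ are rational functions of bounded degree in the line parameter and the $\tan(\ell_j/2)$. Hence, up to finitely many points, the line meets $Z'_{\mathbf v}$ in $O(1)$ intervals on each of which $G$ is monotone. On each interval $A_\ep$ has bounded total variation. Van der Corput's lemma \cite[p.~334]{St} bounds the integral over the interval by $C(\ep R)^{-1/2}$. Integrating over the lines and summing over $\mathbf v$ proves \eqref{e:1inf}.

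\subsection{The $L^2$ estimate}
For $\zeta=(Y_0,\Xi_0)\in\R^{2d}$, put $\varphi_\zeta(Y)=e^{iY\cdot\Xi_0}\varphi(Y-Y_0)$. Here $\varphi\in C_c^\infty(\R^d)$ is normalized so that $\int|\inp f{\varphi_\zeta}|^2d\zeta=\|f\|_2^2$.

\begin{lem}\label{lem:packet}
Fix $z\in\cR$. Let $P$ have kernel $A'(X,Y)e^{i\Phi}$, where $A'$ and all its derivatives are bounded, and put $\Omega=\{(Y,-\partial_Y\Phi):(X,Y)\in\supp A'\}$. Then
\[
\|Pf\|_2^2\lesssim\int(1+\dist(\zeta,\Omega))^{-2}\,|\inp f{\varphi_\zeta}|^2\,d\zeta .
\]
\end{lem}

\begin{proof}
By \eqref{resc}, the linear map $\mathcal C:(Y,-\partial_Y\Phi)\mapsto(X,\partial_X\Phi)$ and its inverse are uniformly bounded. Let $\zeta'=(X_0,\Xi_0')$. The number $\inp{P\varphi_\zeta}{\varphi_{\zeta'}}$ vanishes unless some point $(X_1,Y_1)\in\supp A'$ lies within distance $O(1)$ of $(X_0,Y_0)$. Let $\zeta_1\in\Omega$ correspond to that point.

Expand $\Phi$ at $(X_1,Y_1)$, absorb the quadratic part into the amplitude, and integrate by parts. For every $J$ we get
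\[
|\inp{P\varphi_\zeta}{\varphi_{\zeta'}}|\lesssim_J(1+|\zeta-\zeta_1|+|\zeta'-\mathcal C\zeta_1|)^{-J}.
\]
For $J=2d+2$ this is $\lesssim(1+\dist(\zeta,\Omega))^{-1}(1+|\zeta'-\mathcal C\zeta|)^{-2d-1}$. Since $f=\int\inp f{\varphi_\zeta}\varphi_\zeta\,d\zeta$, Schur's test gives the result.
\end{proof}

We prove \eqref{e:22}. On the support of $A$ we have $\theta(|\xi|^2+|\eta|^2)\ge c_1R$ for a constant $c_1>0$. We split $A_\ep$ into two parts with the cutoff $\psi_0(4\theta|\eta|^2/(c_1R))$. By \eqref{forms}, both parts have bounded $(X,Y)$-derivatives. On one part $\theta|\eta|^2\gtrsim R$, and on the other $\theta|\xi|^2\gtrsim R$. Transposition interchanges the two cases, so we consider only the first.

For each $z$, let $P_z$ and $\Omega_z$ be the corresponding operator and set in Lemma~\ref{lem:packet}. We claim that, for every $\zeta$ and every $D\ge1$,
\begin{equation}\label{claim}
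|\{z\in\cR:\dist(\zeta,\Omega_z)\le D\}|\lesssim D\ep .
\end{equation}
If $D\ge cR^{1/2}$, this is trivial because $D\ep\gtrsim1$. Let $D<cR^{1/2}$ with $c$ small, and let $z$ belong to the set. On $\Omega_z$ we have $\theta|\eta|^2\sim R$, $\theta|\xi|^2\lesssim R$, and $|G|\le2\ep R$. By \eqref{forms}, at the point $\zeta$ we therefore have
\[
\theta|\eta|^2\gtrsim R,\qquad|G|\lesssim\ep R+DR^{1/2}\lesssim D\ep R .
\]
Fixing $\zeta$ means fixing $(y,\eta)$. So \eqref{claim} follows from Lemma~\ref{lem:ray}(ii).

Summing \eqref{claim} over dyadic $D$ gives $\int_\cR(1+\dist(\zeta,\Omega_z))^{-2}dz\lesssim\ep$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:packet},
\[
\Big\|\int e^{im\cdot t}P_zf\,dz\Big\|_2^2\lesssim\int_\cR\|P_zf\|_2^2\,dz\lesssim\ep\|f\|_2^2 .
\]
This proves \eqref{e:22}, and hence Proposition~\ref{prop:R}.

\subsection{Proof of Theorem~\ref{thm:core}}
In the rescaled variables, $T_m[\chi\chi_\sigma]$ is a bounded multiple of $\prod_{j\in B}\sigma_j\cdot\cO[A]$, with the admissible amplitude
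\[
A=\chi\chi_\sigma\prod_j\Big(\frac{\sigma_j}{2\pi i\sin\ell_j}\Big)^{1/2}.
\]
Returning to the original variables multiplies $L^{q'}\to L^q$ norms by $\prod_j\sigma_j^{-\delta}$. These two factors together give $w_q(\sigma)$.

Write $A=\sum_{R\ge1}A^R$, where $A^1=A\psi_0(\theta V^2)$ and $A^R=A\psi(\theta V^2/R)$ for dyadic $R\ge2$. By \eqref{forms}, each $A^R$ satisfies the hypotheses of Proposition~\ref{prop:R}. Let $T^R$ be the corresponding part of $T_m[\chi\chi_\sigma]$. Then $\|T^R\|_{q'\to q}\lesssim w_q(\sigma)R^{-\nu}$.

Next we apply $H_1$ to the kernel:
\[
2H_1(A^Re^{i\Phi})=e^{i\Phi}\big[(x_1^2+\xi_1^2-i\cot\ell_1)A^R-2i\xi_1\partial_{x_1}A^R-\partial_{x_1}^2A^R\big].
\]
Put $Q=\sigma_1^{-1}(R/\theta)^{1/2}$. On the support of $A^R$ we have $|x_1|+|\xi_1|\lesssim Q$. The same bound holds for all $(X,Y)$-derivatives of $x_1$ and $\xi_1$, and it persists after one $z$-derivative. Moreover, $\partial_{x_1}=\sigma_1^{-1/2}\partial_{X_1}$ and $\sigma_1^{-1/2}\le Q$. So the bracket is $Q^2$ times an admissible amplitude supported in $\supp A^R$. Proposition~\ref{prop:R} gives $\|H_1T^R\|_{q'\to q}\lesssim Q^2w_q(\sigma)R^{-\nu}$.

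The semigroup $e^{-sH_1}$ is contractive on $L^q$, and hence so is $P_\lambda=\lambda(H_1+\lambda)^{-1}$. Since $\Psi=I-P_\lambda=\lambda^{-1}P_\lambda H_1$, the two bounds above give
\[
\|\Psi T^R\|_{q'\to q}\lesssim w_q(\sigma)R^{-\nu}\min\Big\{1,\frac R{\lambda\theta\sigma_1^2}\Big\}.
\]
As $0<\nu<1$, summation over $R$ proves the theorem. \qed

\section{Estimates in the supremum norm}\label{sec:sup}

Proposition~\ref{prop:bdd} can fail for $q=\infty$, and we now find a substitute. A system is called \emph{cyclic} if $\sum_jc_jv_j=0$ for some positive integers $c_j$, $j\in E$. Thus an inclusion $S\subsetneq S'$ is cyclic exactly when the system $(\cV|S')/S$ is.

\begin{prop}\label{prop:sup}
Let $q=\infty$. Suppose that $F_\infty(E)\le0$ and that $F_\infty(S)<0$ for all nonempty $S\subsetneq E$. Then $N_\lambda(\cV)^2\lesssim\log\lambda$ for $\lambda\ge2$. If $F_\infty(E)<0$, or if $\cV$ is not cyclic, then $N_\lambda(\cV)\lesssim1$.
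\end{prop}

\begin{proof}
For $x\in\R$ put $\varrho=(1+x^2)^{1/3}$. The classical bounds for Hermite functions \cite[Lemma 1.5.1]{Th} imply
\begin{align*}
h_k(x)^2&\lesssim(\varrho+|2k+1-x^2|)^{-1/2}&&\text{for all }x,\\
h_k(x)^2&\lesssim\varrho^{-1/2}\big(1+(x^2-2k-1)/\varrho\big)^{-2}&&\text{for }x^2\ge2k+1 .
\end{align*}
For $s\in\N_0$ let $i_s=\max\{0,\lfloor x^2/2-2^s\varrho\rfloor\}$. If $k\ge i_0$, the first bound gives $h_k(x)^2\lesssim(1+k-i_0)^{-1/2}$. If $i_s\le k<i_{s-1}$, then $x^2-2k-1\ge2^s\varrho$ and $1+k-i_s\lesssim2^s\varrho$, and we use the second bound. Altogether,
\[
h_k(x)^2\lesssim\sum_{s:\,i_s\le k}2^{-s}(1+k-i_s)^{-1/2}.
\]

Now $N_\lambda(\cV)^2$ is the supremum, over $x$ and $m$, of the sum of $\prod_jh_{k_j}(x_j)^2$ over the $k$ with $\max k_j\le\lambda$ and $\sum k_jv_j=m$. Insert the last inequality in each variable and translate $k$. This gives
\[
N_\lambda(\cV)^2\lesssim\sup_m\sum_{\substack{0\le k_j\le\lambda\\ \sum k_jv_j=m}}\prod_j(1+k_j)^{-1/2}.
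\]
Group the terms according to the conditions $\sigma_j^{-1}\le1+k_j<2\sigma_j^{-1}$. The $k_j$ with $j\notin B$ determine the others. So each group contributes at most
\[
\prod_{j\notin B}\sigma_j^{-1}\prod_{j\in E}\sigma_j^{1/2}=w_\infty(\sigma).
\]
There are $O(\log\lambda)$ values of $\smax$. Thus \eqref{strict} and \eqref{sum} give the logarithmic bound, and they give a uniform bound if $F_\infty(E)<0$.

Suppose that $\cV$ is not cyclic. By Stiemke's theorem \cite{Sti}, there is a $t$ with $\ell_j(t)\ge0$ for all $j$ and $\ell_i(t)>0$ for some $i$. Then every term of the sum satisfies $k_i\lesssim|m|\lesssim\max_jk_j$. With $\mu=(1+|m|)^{-1}$, only groups with $\smin\lesssim\mu\lesssim\smax$ occur. For these, \eqref{strict} gives
\[
w_\infty(\sigma)\lesssim\prod_j\min\{\sigma_j/\mu,\ \mu/\sigma_j\}^{\gamma/n},
\]
and the sum over $\sigma$ is $O(1)$.
\end{proof}

\section{Completion of the proof}\label{sec:end}

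\subsection{Proof of Theorem~\ref{thm:decay}}
We have $\Psi\ge1/2$ on the span of $\{h_k:k_1\ge\lambda\}$. By \eqref{major}, it suffices to show that $\|\Psi T_m[\rho]\|_{q'\to q}\lesssim\lambda^{-\nu}$.

Let $(p,\nu')$ be close to $(q,\nu)$, with $\nu'\le\delta_p$. By \eqref{w},
\[
w_p(\sigma)(\sigma_1^2\smin)^{-\nu'}=\exp\int_0^\infty\big(F_p(S_u)+2\nu'\mathbf 1_{\{1\in S_u\}}+\nu'\mathbf 1_{\{S_u\ne\emptyset\}}\big)\,du .
\]
By \eqref{hyp}, the integrand is at most some $-\gamma<0$ whenever $\emptyset\neq S_u\ne E$. So the expression is at most $\smax^{-F_p(E)-3\nu'}(\smin/\smax)^\gamma$. Theorem~\ref{thm:core} and \eqref{sum} now give, for bumps $\chi$ at scale $\tau$,
\begin{equation}\label{final}
\|\Psi T_m[\chi]\|_{p'\to p}\lesssim\lambda^{-\nu'}\tau^{-F_p(E)-3\nu'} .
\end{equation}
There are three cases.

If $F_q(E)<-3\nu$, take $(p,\nu')=(q,\nu)$ and sum over $\tau$.

If $F_q(E)=-3\nu$ and $\nu<\delta$, take $p=q$ and $\nu'=\nu\pm\gamma'$ with $\gamma'>0$ small. The resulting bound $\lambda^{-\nu}\min_\pm(\lambda\tau^3)^{\pm\gamma'}$ is summable in $\tau$.

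If $F_q(E)=-3\nu$ and $\nu=\delta$, then $r(E)=(d+3)\delta_q$. Take $\nu'=\delta_p$. Then \eqref{final} is the hypothesis of Lemma~\ref{lem:KT}, with $M=\Psi$, $L=\lambda^{-1}$, and $c=d+3$. \qed

\subsection{Upper bounds in Theorem~\ref{thm:main}}
The case $q=2$ is trivial, so let $q>2$. Let $\cV=(\omega_j)$ and $\lambda\sim\Lambda$. Every $h_k$ with eigenvalue $\lambda$ satisfies $\max_jk_j\sim\Lambda$. Splitting an eigenfunction into $d$ orthogonal parts and relabeling, we may assume that $k_1\sim\Lambda$ for all its terms. We apply Lemma~\ref{lem:factor} with a set $S_0$ chosen as follows.

\medskip\noindent
\emph{The factor $\cV|S_0$ when $F_q^*\ge0$.} Let $S_0$ be a minimal nonempty set with $F_q(S_0)=F_q^*$. The factor is $O(\Lambda^{F_q^*/2})$. For $F_q^*>0$ this is Proposition~\ref{prop:grow}. For $F_q^*=0$ it follows from Proposition~\ref{prop:bdd} if $q<\infty$. It follows from Proposition~\ref{prop:sup} if $q=\infty$, since positive frequencies do not form a cyclic system.

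\medskip\noindent
\emph{The factor $\cV|S_0$ when $F_q^*<0$.} Among the sets containing $1$, let $S_0$ be a minimal one on which $F_q$ is largest. Put $\nu=\min\{\delta,-F_q^*/3\}$, so that $\beta(q)=-\nu/2$. Since $F_q^*\ge F_q(\{1\})=\delta-1$, we have $\nu\le1/4$. Equality holds only if $q=4$ and $F_4^*=-3/4$.

Suppose $q<\infty$ and $\nu<1/4$. Then $F_q(S_0)\le F_q^*\le-3\nu$, and minimality gives \eqref{hyp} for the frequencies $(\omega_j)_{j\in S_0}$. Theorem~\ref{thm:decay} bounds the factor by $C\Lambda^{-\nu/2}$.

Suppose $\nu=1/4$. Then $S_0=\{1\}$, and we use
\begin{equation}\label{L4}
\|h_k\|_4\sim k^{-1/8}(\log k)^{1/4},\qquad k\ge2,
\end{equation}
from \cite[Lemma~1]{Mk}.

Suppose $q=\infty$. Since $F_\infty^*\in\frac12\Z$, we have $F_\infty^*=-1/2$ and again $S_0=\{1\}$. We use $\|h_k\|_\infty\lesssim k^{-1/12}$.

\medskip\noindent
\emph{The factor $\cV/S_0$.} In all cases $F_q(S)\le F_q(S_0)$ for $S\supset S_0$. If $q<\infty$, then \eqref{quot} and Proposition~\ref{prop:bdd} show that this factor is $O(1)$.

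If $q=\infty$, then $F_\infty(S_0)=F_\infty^*$. Extend $S_0$ to a maximal chain $S_0\subsetneq\dots\subsetneq S_J$ of sets with this value. By maximality and \eqref{quot}, each system $(\cV|S_i)/S_{i-1}$ satisfies the hypotheses of Proposition~\ref{prop:sup}. Likewise, the function $F_\infty$ of $\cV/S_J$ is negative on all nonempty sets. Repeated use of Lemma~\ref{lem:factor} therefore produces a factor $O((\log\Lambda)^{1/2})$ for each cyclic step, and $O(1)$ for every other factor. The total is $O((\log\Lambda)^{\mathfrak k/2})$.

This proves the upper bounds.

\subsection{Lower bounds in Theorem~\ref{thm:main}}
For each large integer $N$ we construct examples with eigenvalue $CN(1+o(1))$, where $C>0$ depends only on the type of example. So we can place the eigenvalue in $[\Lambda,2\Lambda]$ with $N\sim\Lambda$. The first two constructions are variants of those in \cite[Section~5]{KT}.

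\medskip\noindent
\emph{One excited mode.} Take $k=(N,0,\dots,0)$. At least half of the $L^2$ mass of $h_N$ lies in an interval of length $O(N^{1/2})$. H\"older's inequality gives $\|h_k\|_q\gtrsim N^{-\delta/2}$. For $q=4$, \eqref{L4} supplies the logarithm.

\medskip\noindent
\emph{Focusing at the origin or at a turning point.} The standard asymptotics of Hermite functions \cite[Section 8.22]{Sz} show that, for large even $k$ and a small constant $c_0$,
\begin{equation}\label{lower1d}
\begin{aligned}
|h_k(x)|&\sim k^{-1/4}&&\text{for }|x|\le c_0k^{-1/2},\\
|h_k(x)|&\sim k^{-1/12}&&\text{for }|x-\sqrt{2k+1}|\le c_0k^{-1/6}.
\end{aligned}
\end{equation}
For nonempty $S$, the lattice
\[
\cL(S)=\{l\in(2\Z)^d:\ \supp l\subset S,\ \omega\cdot l=0\}
\]
has rank $|S|-r(S)$. For $\alpha\in\{1,1/3\}$ and a small $c>0$, put
\[
\cK_0=\{2N\mathbf 1_S+l:\ l\in\cL(S),\ |l|\le cN^\alpha\}.
\]
Then $\#\cK_0\sim N^{\alpha(|S|-r(S))}$, and all $h_k$ with $k\in\cK_0$ have the same eigenvalue.

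Let $I$ be an interval of length $cN^{-\alpha/2}$, centered at $0$ if $\alpha=1$ and at $\sqrt{4N+1}$ if $\alpha=1/3$. Consider the box where $x_j\in I$ for $j\in S$ and $|x_j|\le1$ for $j\notin S$. By \eqref{lower1d}, each $h_k$ with $k\in\cK_0$ has constant sign on this box and size $\sim N^{-\alpha|S|/4}$. With suitable signs, $u=\sum_{k\in\cK_0}\pm h_k$ satisfies
\[
\frac{\|u\|_q}{\|u\|_2}\gtrsim N^{\alpha\left(\frac{|S|-r(S)}2-\frac{|S|}4-\frac{|S|}{2q}\right)}=N^{\alpha F_q(S)/2}.
\]
Together with the first example, this completes the proof for $q<\infty$.

\medskip\noindent
\emph{Logarithms for $q=\infty$.} Let $S_0\subsetneq\dots\subsetneq S_J$ be a chain realizing $\mathfrak k$. Take $\cK_0$ as above with $S=S_0$, where $\alpha=1$ if $F_\infty^*\ge0$ and $\alpha=1/3$ otherwise. Then $\alpha F_\infty^*=2\beta(\infty)$.

For $1\le i\le J$ put $E_i=S_i\setminus S_{i-1}$. The quotient $\cL(S_i)/\cL(S_{i-1})$ embeds in $\Z^{E_i}$, so it is free. Hence $\cL(S_i)=\cL(S_{i-1})\oplus\Gamma_i$ for a lattice $\Gamma_i$ whose elements are determined by their coordinates in $E_i$. Since $F_\infty(S_i)=F_\infty(S_{i-1})$, the rank of $\Gamma_i$ is $|E_i|/2$. If the $i$-th step is cyclic, then $\Gamma_i$ contains a vector whose coordinates in $E_i$ are all positive.

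Put $L_i=\lfloor N^{3^{-i-1}}\rfloor$. For a cyclic step define
\[
\cK_i=\{l\in\Gamma_i:\ L_i\le|l|\le L_i^2,\ \ l_j\ge c|l|\ \text{for }j\in E_i\},
\]
and for any other step define
\[
\cK_i=\{2L_i\mathbf 1_{E_i}+l:\ l\in\Gamma_i,\ |l|\le L_i\}.
\]
Counting lattice points shows that $\sum_{k\in\cK_i}\prod_{j\in E_i}k_j^{-1/2}$ is $\sim\log N$ for a cyclic step and $\sim1$ otherwise.

Consider the sums $k=k^0+\dots+k^J$ with $k^i\in\cK_i$. They are distinct, as one sees by reading off the coordinates in $E_J,E_{J-1},\dots$ in turn. They have even entries and a common value of $\omega\cdot k$. Since $L_1^2=o(N^{1/3})$ and $L_{i+1}^2=o(L_i)$, we have $k_j=k^0_j+o(N^{1/3})$ for $j\in S_0$, and $k_j\sim k^i_j$ for $j\in E_i$. In particular $k\in\N_0^d$.

Let $x_j$ be the center of $I$ for $j\in S_0$, and let $x_j=0$ otherwise. By \eqref{lower1d}, the common eigenvalue $\lambda$ satisfies
\[
\|\Pi_\lambda\|_{2\to\infty}^2\ge\sum_kh_k(x)^2\gtrsim N^{\alpha F_\infty^*}(\log N)^{\mathfrak k}.
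\]
This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
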